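\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,amsmath}
\newcommand{\Mod}[1]{\ (\mathrm{mod}\ #1)}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{conjecture}{Conjecture}

\begin{document}
\title{Zeros of Dirichlet $L$-functions beyond Ingham's Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every fixed $\sigma$ with $1/2<\sigma<1$, the zero density bound $(qT)^{3(1-\sigma)/(2-\sigma)}$ of Ingham and Montgomery can be lowered by a power of $qT$. This holds for all moduli $q$, and so for the Riemann zeta-function. A power saving was previously known only for $\sigma>7/10$. To obtain it, we improve on the mean value theorem for the sixth moment of character sums whose length is slightly more than the cube root of the conductor.
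\end{abstract}

\maketitle

\section{Introduction}
Many results on the primes need only a bound for the number of exceptions to the Riemann Hypothesis. Write $N(\sigma,T,\chi)$ for the number of zeros $\beta+i\gamma$ of $L(s,\chi)$ with $\beta\geq\sigma$ and $|\gamma|\leq T$, and $N(\sigma,T)$ for the same count for $\zeta(s)$. The bound one would like is the following.

\begin{conjecture}[Density Hypothesis]
For $1/2\leq\sigma\leq1$, $q\geq1$ and $T\geq2$,
$$\sum_{\chi\Mod{q}}N(\sigma,T,\chi)\ll_\epsilon(qT)^{2(1-\sigma)+\epsilon}.$$
\end{conjecture}

The classical approximation to this is
\begin{equation}\label{ingham}
\sum_{\chi\Mod{q}}N(\sigma,T,\chi)\ll_\epsilon(qT)^{\frac{3(1-\sigma)}{2-\sigma}+\epsilon},
\end{equation}
due to Ingham \cite{Ingham} in 1940 for $q=1$ and to Montgomery (Theorem 12.1 of \cite{Topics}) in general. Far from the critical line much more is known. Huxley \cite{Huxley} obtained the exponent $3(1-\sigma)/(3\sigma-1)$, which is smaller for $3/4<\sigma<1$, and the preprint \cite{OpenAI} excludes zeros with $\beta>7/8$. Guth and Maynard \cite{GM} improved Ingham's exponent for $\sigma>7/10$, and Chen, Gupta and Li \cite{CGL} extended their method to Dirichlet $L$-functions.

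On the critical line itself, Alp\"oge and Furman \cite{AF} have located more than two thirds of the zeros of $\zeta(s)$. Just to its right, Dickinson \cite{Dickinson} reduced the power of the logarithm in Montgomery's theorem when $\sigma-1/2\leq27\log\log(qT)/\log(qT)$. To our knowledge, however, the exponent in (\ref{ingham}) has not been lowered at any point of $1/2<\sigma\leq7/10$. We lower it at all of them.

\begin{theorem}\label{density}
There is an absolute constant $\delta_1>0$ such that
$$\sum_{\chi\Mod{q}}N(\sigma,T,\chi)\ll_\sigma(qT)^{\frac{3(1-\sigma)}{2-\sigma}-\delta_1\left(\sigma-\frac12\right)^3}$$
for all $1/2<\sigma\leq4/5$, $q\geq1$ and $T\geq2$.
\end{theorem}

Taking $q=1$, and using Huxley's bound for $\sigma>4/5$, we obtain the following.

\begin{corollary}
For every $1/2<\sigma<1$ there is $\delta(\sigma)>0$ such that
$$N(\sigma,T)\ll_\sigma T^{\frac{3(1-\sigma)}{2-\sigma}-\delta(\sigma)}.$$
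\end{corollary}

This falls well short of the Density Hypothesis. The constant $\delta_1$ is effective but very small, and we have not computed it.

In the proof of (\ref{ingham}), the worst case is a character sum of length $(qT)^{1/(4-2\sigma)}$. The mean value theorem is wasteful for its square, which is shorter than $qT$, and also for its cube, which is longer. Theorem \ref{density} comes from a better estimate for the cube. A star on a sum denotes primitive characters or reduced residues.

\begin{theorem}\label{moment}
There is an absolute constant $0<\delta_2\leq1$ with the following property. Let $0<\eta\leq1/2$, and let $w$ be a smooth function supported on $[1,2]$. Let $N,q,T\geq1$, put $X=N^3$, and suppose that $X^\eta\leq qT\leq X^{1-\eta}$. Then
\begin{equation}\label{sixth}
\sideset{}{^*}\sum_{\chi\Mod{q}}\int_{T\leq1+|t|\leq2T}\bigg|\sum_nw\Big(\frac nN\Big)\chi(n)n^{-it}\bigg|^6dt\ll_{\eta,w}X^{2-\delta_2\eta^2}.
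\end{equation}
\end{theorem}

The mean value theorem gives $X^{2+\epsilon}$. To reach every $\sigma>1/2$, it is essential that $\eta$ can be arbitrarily small.

Theorem \ref{moment} is a form of the ternary additive divisor problem, averaged over as few as $X^\eta$ shifts. Baier, Browning, Marasingha and Zhao \cite{BBMZ} saved a power in that problem using $X^{1/6+\epsilon}$ shifts; see \cite{DLY,PP} for the cuspidal analogue. Matom\"aki, Radziwi\l\l\ and Tao \cite{MRT} need far fewer shifts but save less than a power, which does not suffice here. See also \cite{Walsh} for recent work on divisor correlations.

We prove Theorem \ref{moment} by the circle method. After Poisson summation, it amounts to showing that certain sums of Kloosterman sums do not concentrate on a short range of residues. If the modulus has two small prime factors $d$ and $\ell$, then varying $d$ gives a family of operators whose pairwise products have very few large singular values. The factor $\ell$ shows that concentration would require many. Points of the circle with no approximation of this shape are treated separately, using a Poincar\'e series.

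Several of these ideas have precedents. The use of factorable moduli follows Jutila \cite{Jutila} and Munshi \cite{Munshi}. Playing a trace bound against a multiplicity is the idea of Sarnak and Xue \cite{SX}. Our trace bound adapts the toric method of Denef and Loeser \cite{DL} to a sum that is degenerate for its Newton polyhedron.

Section \ref{moment proof} contains the proof of Theorem \ref{moment}, and Theorem \ref{density} is deduced in Section \ref{density proof}.

We write $\epsilon$ for a small positive number, not necessarily the same at each occurrence, and $r\sim R$ for $R\leq r<2R$. For real $x$, $\|x\|$ is the distance to the nearest integer. For a matrix, $\|\cdot\|_p$ is the Schatten $p$-norm and $\|\cdot\|$ is the operator norm. The Kloosterman sum is $S(m,n;r)$.

\section{The Sixth Moment}\label{moment proof}
In this section $X$ is large, and implied constants may depend on $\eta$, $w$ and $\epsilon$. Let $A\geq20$ be a large absolute constant. An exponent written as $O(1)$ is independent of both $A$ and $\eta$. Set
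$$H=X^{\eta/2},\qquad H_1=\lfloor X^{\eta/4}\rfloor,\qquad k=\lceil5/\eta\rceil,$$
$$Z=X^{\eta^2/(200A^3)},\qquad K=Z^A,\qquad D=K^A,\qquad\Lambda=D^{16k},\qquad P=\Lambda D.$$
Since $16k+1\leq100/\eta$, we have
\begin{equation}\label{sizes}
P^A\leq H\qquad\text{and}\qquad H_1^k\geq X.
\end{equation}
Let $\mathcal P$ be the set of products $\ell d$ of primes $\ell\sim\Lambda$ and $d\sim D$.

\subsection{Initial Manipulations}
Define
$$G(\alpha)=\sum_{n_1,n_2,n_3}w\Big(\frac{n_1}N\Big)w\Big(\frac{n_2}N\Big)w\Big(\frac{n_3}N\Big)e(\alpha n_1n_2n_3)=\sum_n\mathbf a(n)e(\alpha n).$$
Let $\mathcal I$ be the set of real $\beta$ with $TX^{-\epsilon}\leq1+X|\beta|\leq TX^\epsilon$. Let $\mathcal B\subset\R/\Z$ be the union of the disjoint sets $b/q+\mathcal I$ with $(b,q)=1$. Note that $\|q\alpha\|\leq1/H$ on $\mathcal B$.

\begin{lemma}\label{additive}
The left side of (\ref{sixth}) is $\ll1+X\int_{\mathcal B}|G(\alpha)|^2d\alpha$.
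\end{lemma}
\begin{proof}
By Gauss sums and orthogonality,
$$\sideset{}{^*}\sum_{\chi\Mod{q}}\Big|\sum_n\mathbf a(n)\chi(n)n^{-it}\Big|^2\leq\sideset{}{^*}\sum_{b\Mod{q}}\Big|\sum_n\mathbf a(n)e(bn/q)n^{-it}\Big|^2.$$
Let $V$ be smooth, supported on $[1/2,9]$ and equal to $1$ on $[1,8]$. By Fourier inversion the last inner sum is
$$\int_\R G(b/q+\beta)\int V(x/X)x^{-it}e(-\beta x)\,dx\,d\beta.$$
Integrating by parts in $x$, we may restrict to $\beta\in\mathcal I$ with negligible error. What remains is $\int V(x/X)g(x)x^{-it}dx$, where $g(x)=\int_{\mathcal I}G(b/q+\beta)e(-\beta x)d\beta$. Now apply Plancherel's theorem, first in $t$ and then in $x$.
\end{proof}

For a finitely supported sequence $\lambda$ and $(a,r)=1$, put
\begin{equation}\label{Fdef}
\varphi(\theta)=\sum_m\lambda(m)e(m\theta),\qquad F_r(a)=\frac1{\sqrt r}\sideset{}{^*}\sum_{x\Mod{r}}\varphi\Big(\frac xr\Big)e\Big(\frac{\overline{ax}}r\Big).
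\end{equation}
Thus $\sqrt rF_r(a)=\sum_m\lambda(m)S(\bar a,m;r)$. By Parseval's identity,
\begin{equation}\label{parseval}
\sideset{}{^*}\sum_{a\Mod{r}}|F_r(a)|^2\leq\sideset{}{^*}\sum_{x\Mod{r}}|\varphi(x/r)|^2.
\end{equation}

\begin{lemma}[Poisson summation]\label{poisson}
For $(a,r)=1$ and $r\leq X$ we may write $G(a/r+\beta)=G_0+G_1$, with the following properties.

\textup{(i)} $G_0\ll X^\epsilon(N+X/r)$, and $G_0\ll1$ if $|\beta|>X^{\epsilon-1}$.

\textup{(ii)} Let $\mathcal F$ be a set of reduced fractions $a/r$ modulo $1$ with $r\sim R$, and let $1\leq B\leq X$. Then
$$\sum_{a/r\in\mathcal F}\int_{B\leq1+X|\beta|\leq4B}|G_1|^2d\beta\ll1+X^\epsilon\sum_{f\leq2R}\mathcal E_f,\qquad\mathcal E_f=\frac{Xf}{R^3B^2}\sup_\lambda\sum_{\substack{a/r\in\mathcal F\\f|r}}|F_{r/f}(a)|^2.$$
The supremum is over $|\lambda|\leq1$ supported on $0<|m|\leq X^{\epsilon-1}R^3B^3/f^2$.

\textup{(iii)} $\mathcal E_f\ll X^\epsilon B(R^2+R^3B^3/X)f^{-2}$.
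\end{lemma}
\begin{proof}
Let $W(\mathbf y)=w(y_1)w(y_2)w(y_3)e(\beta Xy_1y_2y_3)$. By Poisson summation,
$$G\Big(\frac ar+\beta\Big)=\frac X{r^3}\sum_{\mathbf m\in\Z^3}\hat W\Big(\frac{N\mathbf m}r\Big)\mathcal C(\mathbf m),\qquad\mathcal C(\mathbf m)=\sum_{\mathbf x\Mod{r}}e\Big(\frac{ax_1x_2x_3+\mathbf m\cdot\mathbf x}r\Big).$$
Sum over $x_1$, sort by $g=(x_3,r)$, and sum over $x_2$. This gives
$$\mathcal C(\mathbf m)=r\sum_{g|(r,m_1,m_2)}gS(m_3,-\bar am_1m_2/g^2;r/g).$$
Selberg's identity $S(m,n;c)=\sum_{h|(m,n,c)}hS(1,mn/h^2;c/h)$ then yields
\begin{equation}\label{C}
\mathcal C(\mathbf m)=r\sum_{f|r}f\nu_f(\mathbf m)S(\bar a,-m_1m_2m_3/f^2;r/f),
\end{equation}
where $\nu_f(\mathbf m)$ counts the factorisations $f=gh$ with $g|(m_1,m_2)$ and $h|(m_3,m_1m_2/g^2)$. It does not depend on $a$ or $r$, and it vanishes unless $f^2|m_1m_2m_3$.

Let $G_0$ consist of the terms with $m_1m_2m_3=0$. Integration by parts shows that these are negligible if $|\beta|>X^{\epsilon-1}$, and otherwise confines them to $|m_i|\leq X^\epsilon r/N$. Suppose exactly one coordinate vanishes, by symmetry $m_3$. Then $\mathcal C(\mathbf m)\ll X^\epsilon r(r,m_1m_2)$ by (\ref{C}), and such terms give $O(X^\epsilon N)$. The origin gives $O(X^{1+\epsilon}/r)$. For the whole axis $m_1=m_2=0$, reversing Poisson summation in $m_3$ gives
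$$\ll\frac{N^2}r\sum_{n\leq2N}(n,r)\ll\frac{X^{1+\epsilon}}r.$$
The other axes are the same, and (i) follows.

For (ii), put $\rho=r/R$ and $\beta'=\rho^3\beta$. Rescaling by $\rho$,
$$\hat W\Big(\frac{N\mathbf m}r\Big)=\rho^3\int\prod_iw(\rho y_i)\,e\Big(\beta'Xy_1y_2y_3-\frac NR\mathbf m\cdot\mathbf y\Big)d\mathbf y.$$
Regard this as a function of independent variables $\beta'$ and $\rho\in[1,2]$. The Hessian of $y_1y_2y_3$ is non-singular on the support, so by stationary phase this function and its $\rho$-derivative are $O(B^{-3/2})$. Both are negligible unless all $|m_i|\leq X^\epsilon RB/N$.

Apply Cauchy's inequality to the sum over $f|r$, and change variable from $\beta$ to $\beta'$. Then separate $\rho$ from $r$ by the inequality $|\phi(\rho)|^2\ll\int_1^2(|\phi|^2+|\phi'|^2)$. Grouping terms by $m=-m_1m_2m_3/f^2$ gives (ii).

Each class modulo $r/f$ has at most $f$ lifts modulo $r$, so (iii) follows from (\ref{parseval}) and the large sieve.
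\end{proof}

\subsection{Cycles of Kloosterman Sums}
We need square-root cancellation in the following sum, with no exceptional set of coefficients.

\begin{lemma}\label{cycle}
Let $n\geq2$, let $p$ be prime and let $h_1,\dots,h_n\in\F_p^\times$. With indices read modulo $n$,
$$\sum_{a_1,\dots,a_n\in\F_p^\times}\ \prod_{i=1}^nS(\bar a_i,\bar a_{i+1};p)\,e\Big(\frac{h_ia_i}p\Big)\ll_np^n.$$
\end{lemma}
\begin{proof}
This is the exponential sum over the torus $U=\mathbb G_m^{2n}$ attached to
$$f=\sum_i(h_ia_i+x_i+y_i),\qquad y_i=(x_ia_ia_{i+1})^{-1}.$$
Work over $\bar\F_p$, and write $\mathcal L(f)$ for the Artin--Schreier sheaf. We use three known results.

(a) The eigenvalues of Frobenius on $H^i_c(U,\mathcal L(f))$ have modulus at most $p^{i/2}$ (Th\'eor\`eme 3.3.1 of \cite{Deligne}). The total dimension of these groups is $O_n(1)$ by \cite{Katz}.

(b) A constructible sheaf on an affine variety has no cohomology above the dimension of the variety (Expos\'e XIV of \cite{SGA4}).

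(c) The extension by zero of $\mathcal L(yz)$ to $\mathbb A^1_y\times\mathbb P^1_z$ is universally locally acyclic over $\mathbb P^1$ (Section 2.4 of \cite{KL}, or Th\'eor\`eme 1.3.1.2 of \cite{Laumon}). Let $\bar{\mathcal L}_\mu$ be its pullback to $\mathbb A^1\times B$ under a morphism $\mu:B\to\mathbb P^1$. By Proposition 2.10 of \cite{Illusie}, for an open immersion $u:B'\to B$ and a constructible sheaf $\mathcal G$ on $B'$,
$$R(1\times u)_*(\bar{\mathcal L}_\mu\otimes\mathcal G)=\bar{\mathcal L}_\mu\otimes Ru_*\mathcal G.$$
In particular, the left side vanishes wherever $\mu=\infty$.

By (a) and the trace formula, it suffices to show that $H^i_c(U,\mathcal L(f))=0$ for $i>2n$.

A real cocharacter of $U$ assigns to each monomial a degree, its order of pole. Write $\alpha_i,\xi_i,\xi_i'$ for the degrees of $a_i,x_i,y_i$, so that $\xi_i+\xi_i'=-\alpha_i-\alpha_{i+1}$. Consider the conditions
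\begin{equation}\label{tropical}
\max(\xi_i,\xi_i')>0\ \Rightarrow\ \xi_i=\xi_i',\qquad\qquad\alpha_i>0\ \Rightarrow\ \max(\xi_{i-1}',\xi_i')\geq\alpha_i.
\end{equation}
Suppose they hold for all $i$. Then each positive $\alpha_i$ has a neighbour $\alpha_{i\pm1}\leq-3\alpha_i$. Hence the positive $\alpha_i$ have total size at most $2/3$ of that of the negative ones, and so $\sum|\alpha_i|\leq-5\sum\alpha_i$. Also $|\xi_i|\leq|\alpha_i+\alpha_{i+1}|$. Therefore the cocharacter lies in the rational cone
$$\mathfrak c=\Big\{|\alpha_i|,|\xi_i|\leq-5\sum_j\alpha_j\ \text{ for all }i\Big\},$$
which contains no line.

Cut the space of cocharacters by the hyperplanes bounding $\mathfrak c$, and by those on which two of the numbers $0,\alpha_i,\xi_i,\xi_i'$ $(1\leq i\leq n)$ are equal. This gives a complete fan, and so a proper toric variety $\bar U$. The cones inside $\mathfrak c$ give an open subset $Y$, with inclusions $j:U\to Y$ and $u:Y\to\bar U$. The map from $Y$ to the affine toric variety of $\mathfrak c$ is proper, and is an isomorphism over $U$. By (b), $H^i(Y,j_!\mathcal L(f))=0$ for $i>2n$. This group equals $H^i_c(U,\mathcal L(f))$ provided that $Ru_*j_!\mathcal L(f)$ vanishes off $Y$, which we now check.

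Let $b\notin Y$ lie in the orbit of the cone $\tau$, and let $B$ be the affine chart of $\tau$. The relative interior of $\tau$ misses $\mathfrak c$, so one of the conditions (\ref{tropical}) fails there. Let $\mathbb G_m$ act by scaling $x_i$ if the first fails, and by scaling $a_i$ if the second fails. In either case one term $\mu$ of $f$ has weight $\pm1$, positive degree, and strictly larger degree than every other term $\mu'$ moved by the action. So $1/\mu$ and each $\mu'/\mu$ are regular on $B$ and vanish at $b$.

The action map $\mathbb G_m\times B\to B$ is smooth and preserves $U$ and $Y\cap B$. It pulls $f$ back to $g+\mu J$, where $g$ is the sum of the unmoved terms, $J$ is regular on $\mathbb G_m\times B$, and $J(t,b)=t^{\pm1}$. The map $(J,\mathrm{pr}_B):\mathbb G_m\times B\to\mathbb A^1\times B$ is therefore \'etale at $(1,b)$. By smooth base change, the stalk of $Ru_*j_!\mathcal L(f)$ at $b$ equals the stalk of $R(1\times u)_*(\bar{\mathcal L}_\mu\otimes j_!\mathcal L(g))$ at $(1,b)$. This is zero by (c).
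\end{proof}

Let $c\leq X$ be a positive integer and let $q'\in\Z$. Let $\Pi$ be the orthogonal projection of $\ell^2((\Z/c\Z)^\times)$ onto the functions supported on
$$\Omega=\{a:\|q'a/c\|\leq1/(4H_1)\}.$$
For a reduced fraction $z=y/d$ with $(d,c)=1$, define $U_z:\ell^2(\Z/c\Z)\to\ell^2((\Z/c\Z)^\times)$ by
$$U_zv(a)=\frac1{\sqrt c}\sum_{\substack{\nu\Mod{c}\\(d\nu+y,c)=1}}v(\nu)\,e\bigg(\frac{\overline{ad(d\nu+y)}}c\bigg).$$
By Parseval's identity, $\|U_z\|\leq1$.

\begin{lemma}[Singular values]\label{schatten}
Let $z=y/d$ and $z'=y'/d'$, with $\Delta=dy'-d'y\neq0$. Let $c^\flat$ be the product of the prime powers $p^j\,\|\,c$ for which $j\geq2$ or $p|q'\Delta$. Then
$$\|\Pi U_zU_{z'}^*\Pi\|_{2k}^{2k}\ll X^\epsilon c^\flat.$$
\end{lemma}
\begin{proof}
Put $V=U_zU_{z'}^*$, and let $M_h$ be multiplication by $e(hq'a/c)$. Let $h$ be a random integer, taking each value $|h|<H_1$ with probability $(H_1-|h|)/H_1^2$. Then $\mathcal K=\mathbb E\,M_h$ is multiplication by a Fej\'er kernel, which is non-negative and is $\gg1$ on $\Omega$. Hence
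\begin{equation}\label{words}
\|\Pi V\Pi\|_{2k}^{2k}\ll\|\mathcal K^{1/2}V\mathcal K^{1/2}\|_{2k}^{2k}=\mathbb E\tr(M_{h_1}VM_{h_2}V^*\cdots M_{h_{2k}}V^*),
\end{equation}
with independent $h_i$. By the Chinese remainder theorem the trace is a product of local traces. All the local operators are contractions, so the local trace at $p^j$ has modulus at most $p^j$.

Let $p|c/c^\flat$. In the kernel of the local factor $V_p$, substitute $t=(d'\nu+y')/(d\nu+y)$. This runs over $\F_p^\times\setminus\{d'/d\}$, and
$$t-\frac{d'}d=\frac\Delta{d(d\nu+y)},\qquad\frac1t-\frac d{d'}=\frac{-\Delta}{d'(d'\nu+y')}.$$
Restore the missing value of $t$, and rescale $a$ and $a'$ by a common unit. We find that $V_p=E_1WE_2+E_3$, where $E_1,E_2$ are diagonal and unitary, $E_3$ has rank one and norm at most $1$, and
$$W(a,a')=p^{-1}S(\bar a,\bar a';p).$$
The matrix $W$ is real and symmetric, and $W^2(a,a')=1_{a=a'}-(p+1)/p^2$. So $W$ is a contraction, and $W^2$ differs from the identity in rank one.

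Dropping each $E_3$ changes the local trace by $O(1)$, and then $E_1$ and $E_2$ cancel. We are left with $\tr(M_{h_1}W\cdots M_{h_{2k}}W)$. If some letter $h_i$ is zero modulo $p$, replace $W^2$ by the identity at a cost of $O(1)$. This deletes the letter and adds its two neighbours together, or leaves a single letter if there were only two. Repeat for as long as possible.

If the process stops with all letters non-zero, the trace is $O(1)$. This follows from Lemma \ref{cycle}, or directly if one letter remains. Otherwise there are $k+1$ disjoint non-empty sets of indices, on each of which $\sum h_i\equiv0\Mod{p}$. In that case we say that $p$ collapses. So (\ref{words}) is
$$\ll X^\epsilon c^\flat\sum_{m|c/c^\flat}m\,\mathbb P(\text{every }p|m\text{ collapses}).$$

There are $O(X^\epsilon)$ ways to choose the sets of indices for all $p|m$. Fix one, and let $m_i$ be the product of the primes $p|m$ for which $i$ is the largest element of one of the sets. Then $\prod_im_i=m^{k+1}$, and $h_i$ is determined modulo $m_i$ by $h_1,\dots,h_{i-1}$. By (\ref{sizes}), the probability is at most
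$$\prod_i\Big(\frac2{m_i}+\frac1{H_1}\Big)\ll\prod_im_i^{-1/k}\leq\frac1m.$$
The lemma follows.
\end{proof}

\subsection{Main Propositions}
Let $\mathcal A_r$ be the set of reduced residues $a$ modulo $r$ with $\|qa/r\|\leq P/H$. In both propositions we suppose that
$$X^{2/5}\leq R\leq X^{3/5},\qquad R\leq M\leq RD,$$
and that $|\lambda|\leq1$ is supported on $|m|\leq M$. By (\ref{parseval}) and the large sieve, each $r\sim R$ satisfies
\begin{equation}\label{trivial}
\sideset{}{^*}\sum_{a\Mod{r}}|F_r(a)|^2\ll M^2.
\end{equation}
The trivial bound for a sum over $r\sim R$ is thus $RM^2$.

\begin{proposition}[Factorable moduli]\label{factorable}
Let $\mathcal R$ be the set of $r\sim R$ with a divisor in $\mathcal P$. Then
$$\sum_{r\in\mathcal R}\sum_{a\in\mathcal A_r}|F_r(a)|^2\ll X^\epsilon RM^2/D.$$
\end{proposition}
\begin{proof}
Write $r=c\ell d$ and $C=R/P$, so that $C/4\leq c\leq2C$. There are $O(X^\epsilon R/D)$ triples $(c,\ell,d)$ for which $(c,\ell d)>1$, or $(c,q)>D$, or the square-full part of $c$ exceeds $D^2$. By (\ref{trivial}) we may discard them.

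Fix $c$ and $\ell$, and let $\bar\ell$ be inverse to $\ell$ modulo $c$. Take $q'=q\bar\ell$ in the definition of $\Omega$. If $a\in\mathcal A_r$ then $\|qa/c\|\leq4P^2/H$, so $a\ell\in\Omega$. In (\ref{Fdef}) write $x=y+d(\ell\bar\ell\nu+cb)$, with $0<y<d$, $\nu$ modulo $c$ and $b$ modulo $\ell$. Parseval's identity modulo $\ell d$ gives
\begin{equation}\label{labels}
\sum_d\sum_{a\in\mathcal A_{c\ell d}}|F_{c\ell d}(a)|^2\leq\sum_z\sum_{b\Mod{\ell}}\|\Pi U_zv_{z,b}\|^2,\qquad v_{t,b}(\nu)=\varphi\Big(\frac{\bar\ell\nu}c+\frac b\ell+\frac t{c\ell}\Big).
\end{equation}
Here $z$ runs over the $O(D^2)$ distinct fractions $y/d$ with $d\sim D$ prime and $d\nmid c$.

We first separate $v_{z,b}$ from $z$. For $\kappa=M/(c\ell)\geq1$ and any smooth vector-valued $\phi$,
$$\sup_{[0,1]}\|\phi\|^2\ll\kappa\int_0^1\big(\|\phi\|^2+\kappa^{-2}\|\phi'\|^2\big).$$
Up to a constant, $\kappa^{-1}\partial_tv_{t,b}$ is the vector formed from $m\lambda(m)/M$, a sequence satisfying the same hypotheses as $\lambda$. Put $P_z=U_z^*\Pi U_z$ and $\tau=C\Lambda M$. Since $\kappa\tau\ll M^2$ and $C\Lambda=R/D$, it suffices to show for each $\ell$ that
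\begin{equation}\label{goal}
\sum_c\sum_z\tr(P_z\varrho)\ll X^\epsilon C\tau,\qquad\varrho=\int_0^1\sum_bv_{t,b}v_{t,b}^*\,dt.
\end{equation}
Note that $0\leq P_z\leq1$ and $\tr\varrho=c\ell\sum|\lambda(m)|^2\ll\tau$.

Let $\Phi(\theta)=(\varphi(\theta+b/\ell))_b\in\mathbb C^\ell$, and call $\theta$ large if $\|\Phi(\theta)\|>C$. Split $v_{t,b}=v^\sharp_{t,b}+v^\flat_{t,b}$, where $v^\sharp_{t,b}$ keeps the $\nu$ for which $\bar\ell\nu/c+t/(c\ell)$ is large. It is enough to prove (\ref{goal}) for the matrices $\varrho^\sharp$ and $\varrho^\flat$ formed from these vectors.

By the large sieve, $v^\sharp_{t,b}$ is supported on $O(M^2/C^2)=O(P^4)$ points. Also $|\Omega|\ll c/H_1$, since $(c,q)\leq D$. Cauchy's inequality then gives
$$\sum_z\tr(P_z\varrho^\sharp)\ll D^2P^4H_1^{-1}\tau\ll\tau.$$

We next show that the trace of $\varrho^\flat$ is spread over many eigenvalues. Let $\Phi^\flat$ be $\Phi$ with its values at large $\theta$ replaced by zero, and put
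$$g(\xi)=\int_0^1|\langle\Phi^\flat(\theta),\Phi^\flat(\theta+\xi)\rangle|^2d\theta.$$
The integrand has period $1/\ell$, and $\bar\ell\nu/c+t/(c\ell)$ is uniformly distributed modulo $1/\ell$. Hence, by Cauchy's inequality in $t$,
$$\|\varrho^\flat\|_2^2\leq c\sum_{\nu\Mod{c}}g(\nu/c).$$
As $c$ varies, a reduced fraction with denominator $c_0$ occurs at most $2C/c_0$ times. For $c_0\leq M/C$ we use $g\leq C^2\int\|\Phi\|^2\ll C^2\Lambda M$. These fractions contribute $O(C^2\Lambda M^2)$ to $\sum_c\sum_\nu g(\nu/c)$.

For larger $c_0$ we use $g\leq g_0$, where $g_0$ is formed from $\Phi$ in place of $\Phi^\flat$. This is a non-negative trigonometric polynomial of degree at most $2M$, with
$$\int_0^1g_0=\ell^2\sum_{m\equiv m'\Mod{\ell}}|\lambda(m)\lambda(m')|^2\ll\Lambda M^2.$$
By the spacing of fractions and Bernstein's inequality, its sum over the reduced fractions with $c_0\sim C_0$ is
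$$\ll C_0^2\int_0^1g_0+\int_0^1|g_0'|\ll(C_0^2+M)\Lambda M^2.$$
Multiplying by $C/C_0$ and summing dyadically over $M/C\leq C_0\leq2C$ again gives $O(C^2\Lambda M^2)$. Therefore
\begin{equation}\label{spread}
\sum_c\|\varrho^\flat\|_2^2\ll C\tau^2/\Lambda.
\end{equation}

Finally, let $\Sigma=\sum_z\tr(P_z\varrho^\flat)$. By Cauchy's inequality and $P_z^2\leq P_z$,
$$\Sigma^2\leq\tr(\varrho^\flat)\tr\Big(\Big(\sum_zP_z\Big)^2\varrho^\flat\Big)\ll\tau\Sigma+\tau\sum_{z\neq z'}|\tr(P_zP_{z'}\varrho^\flat)|.$$
For $z\neq z'$, Lemma \ref{schatten} applies with $c^\flat\ll D^5$. H\"older's inequality for Schatten norms gives
$$|\tr(P_zP_{z'}\varrho^\flat)|\leq\|P_zP_{z'}\|_{2k}\|\varrho^\flat\|_1^{1-1/k}\|\varrho^\flat\|_2^{1/k}\ll X^\epsilon D^3\tau\big(\|\varrho^\flat\|_2/\tau\big)^{1/k}.$$
Thus $\Sigma\ll\tau+X^\epsilon D^4\tau(\|\varrho^\flat\|_2/\tau)^{1/(2k)}$. By (\ref{spread}) and H\"older's inequality, the sum over $c$ is $\ll X^\epsilon C\tau(1+D^4\Lambda^{-1/(4k)})$. As $\Lambda=D^{16k}$, this proves (\ref{goal}).
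\end{proof}

We now treat fractions that have no factorable neighbour. Call a reduced residue $a$ modulo $r$ \emph{isolated} if there is no solution to
$$asc\equiv1\Mod{r},\qquad s\in\mathcal P,\qquad Kr/P\leq c\leq2Kr/P.$$
Call it \emph{irregular} if $qa\equiv t\Mod{r}$ for some positive or negative divisor $t$ of $qQ$, with $1\leq Q\leq X^{1/20}$. Otherwise call it \emph{regular}.

\begin{proposition}[Isolated fractions]\label{isolated}
Let $\mathcal A_r'$ be the set of regular isolated elements of $\mathcal A_r$. Then
$$\sum_{r\sim R}\sum_{a\in\mathcal A_r'}|F_r(a)|^2\ll X^\epsilon RM^2/K.$$
\end{proposition}
\begin{proof}
By (\ref{trivial}) we may discard the $O(X^\epsilon R/P)$ moduli with $(r,q)>P$. Let $\kappa_0\geq0$ be smooth, even and supported on $[-1/10,1/10]$, with integral $1$. Put $\kappa(\theta)=M\sum_n\kappa_0(M(\theta+n))$. For $\psi\in L^2(\R/\Z)$, let $E\psi$ be the vector of the $F_r(a)$ over the remaining pairs $(r,a)$, formed as in (\ref{Fdef}) from $\varphi=\kappa*\psi$. Our $\varphi$ has this form with $\|\psi\|^2\ll M$. It therefore suffices to prove
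\begin{equation}\label{Enorm}
\|E\|^2\ll X^\epsilon RM/K.
\end{equation}

\emph{A majorant.} Let $V$ be smooth and supported on $[1,2]$, with $\hat V(0)=1$. Define
$$\Psi_r(b)=\bigg|\frac1{|\mathcal P|}\sum_{\substack{s\in\mathcal P\\(s,r)=1}}\ \sum_{0<|n|\leq P}\hat V\Big(\frac{nK}P\Big)e\Big(\frac{nb\bar s}r\Big)\bigg|^2.$$
If $a$ is isolated and $b=\bar a$, Poisson summation shows that the sum over all $n\in\Z$ vanishes. The inner sum above is then $-1+o(1)$. Almost all $s\in\mathcal P$ are coprime to $r$, so $\Psi_r(\bar a)\gg1$.

Let $J\in\Z/r\Z$ act on $\mathbb P^1(\Z/r\Z)$ by $[x:y]\mapsto[x:y+Jx]$. Put $v([x:1])=\varphi(x/r)$ for all $x$, and let $v$ vanish at the other points. Writing $\Psi_r(b)=\sum_J\gamma_Je(bJ/r)$, we have
$$\sum_{b\Mod{r}}\Psi_r(b)\bigg|\frac1{\sqrt r}\sideset{}{^*}\sum_x\varphi\Big(\frac xr\Big)e\Big(\frac{b\bar x}r\Big)\bigg|^2=\sum_J\gamma_J\sum_\xi v(\xi)\overline{v(J\xi)},$$
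where $\xi$ runs over the orbit $\{[1:y]\}$. Since $\Psi_r\geq0$, every other orbit would make a non-negative contribution. So we may extend the sum to all $\xi$. The inner sum is then over all $x,x'$ modulo $r$ with $x\equiv x'(1+Jx)$.

Opening the square in $\Psi_r$, we have $J=j\bar u$ with $u=ss'$ and $j=ns'-n's$. If $j=0$ then $s/(s,s')$ divides $n$. These terms therefore have total weight
$$\ll\frac1{|\mathcal P|^2}\sum_{s,s'}\frac{(s,s')}K\ll\frac{X^\epsilon}K.$$
Also $|\varphi|^2\leq\kappa*|\psi|^2$, so $\sum_{x\Mod{r}}|\varphi(x/r)|^2\ll M\|\psi\|^2$ for $r\leq3R$. Sum over $r$ with a smooth weight $g(r/R)\geq0$, where $g$ is supported on $[1/2,3]$ and equals $1$ on $[1,2]$. We obtain
$$\|E\psi\|^2\ll X^\epsilon\frac{RM}K\|\psi\|^2+P^2\max_{j,u}|\langle\mathcal T_{j,u}\psi,\psi\rangle|.$$
Here $0<|j|\leq8P^2$ and $P^2\leq u\leq16P^2$, and $\mathcal T_{j,u}$ is the operator on $L^2(\R/\Z)$ with kernel
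\begin{equation}\label{kernel}
M^2\sum_{(r,u)=1}g\Big(\frac rR\Big)\sum_{\substack{x,x'\in\Z\\r|jxx'-ux+ux'}}\kappa_0\Big(M\Big(\theta-\frac xr\Big)\Big)\kappa_0\Big(M\Big(\theta'-\frac{x'}r\Big)\Big).
\end{equation}
Take $\psi=E^*\zeta$, with $\zeta$ a unit eigenvector for the largest eigenvalue of $EE^*$. Then $\|\psi\|=\|E\|$, $\|E\psi\|=\|E\|^2$ and $|\langle\mathcal T_{j,u}\psi,\psi\rangle|\leq\|E\mathcal T_{j,u}\|\|E\|$. Hence
$$\|E\|^2\ll X^\epsilon RM/K+P^2\max_{j,u}\|E\mathcal T_{j,u}\|^{2/3}.$$
By (\ref{sizes}), with $A$ large enough, (\ref{Enorm}) will follow from
\begin{equation}\label{ET}
\|E\mathcal T_{j,u}\|^2\ll X^\epsilon P^{O(1)}R^6/H.
\end{equation}

Let $M^2f(\theta)$ be the convolution of (\ref{kernel}) with $\kappa$ in the variable $\theta$. This replaces the first $\kappa_0$ by $\kappa_0*\kappa_0$. From now on $F_r(a)$ is formed from $f$, and so depends on $\theta'$. Bounding the operator norm by the Hilbert--Schmidt norm, we see that (\ref{ET}) follows from
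\begin{equation}\label{HS}
\int_0^1\sum_{\substack{r\sim R\\(r,q)\leq P}}\sum_{a\in\mathcal A_r'}|F_r(a)|^2d\theta'\ll X^\epsilon P^{O(1)}R^2/H.
\end{equation}

\emph{A Poincar\'e series.} The triples $(r,x,x')$ in (\ref{kernel}) correspond to the integer matrices
$$\gamma=\begin{pmatrix}u+jx&*\\jr&u-jx'\end{pmatrix},\qquad\det\gamma=u^2,\qquad(r,u)=1.$$
Let $\mathcal M$ be the set of all such matrices, with $r$ of either sign. Put $Q=|j|u$, so that $2\leq Q\leq X^{1/20}$. The set $\mathcal M$ is stable under left multiplication by $\Gamma_1(Q)$. Write
$$\mathbf n(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad\mathbf h=\begin{pmatrix}R^{-1/2}&0\\0&R^{1/2}\end{pmatrix},\qquad\mathbf k(\rho)=\begin{pmatrix}0&1/\rho\\-\rho&0\end{pmatrix}.$$
The matrix $\mathbf h^{-1}\mathbf n(-\theta)\gamma\mathbf n(\theta')\mathbf h$ has diagonal entries $u+j(x-r\theta)$ and $u+j(r\theta'-x')$, lower left entry $jr/R$, and determinant $u^2$. It follows that
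$$f(\theta)=\Theta(\mathbf n(\theta)\mathbf h),\qquad\Theta(\mathbf g)=\sum_{\gamma\in\mathcal M}\Upsilon(\mathbf g^{-1}\gamma\mathbf n(\theta')\mathbf h).$$
Here $\Upsilon$ is a smooth function on real $2\times2$ matrices, supported in a ball of radius $P^{O(1)}$, whose derivatives of order at most $3$ are $\ll P^{O(1)}$. The function $\Theta$ on $SL_2(\R)$ is left invariant under $\Gamma_1(Q)$.

Let $\omega$ be smooth and supported on $[-1,1]$, with $\sum_n\omega(\xi+n)=1$. For each of the at most $Q^2$ cosets $\sigma\in\Gamma_1(Q)\backslash SL_2(\Z)$, and for $1\leq\rho\leq2$, put
$$f_{\sigma,\rho}(\xi)=\omega(\xi)\Theta(\sigma\mathbf n(-\xi)\mathbf h\mathbf k(\rho)),\qquad\Xi(m)=\sup_{\sigma,\rho}|\hat f_{\sigma,\rho}(m/Q)|.$$
We claim that
\begin{equation}\label{Xi}
\int_0^1\sum_{m\in\Z}(1+|m|/R)^4\,\Xi(m)^2d\theta'\ll X^\epsilon P^{O(1)}.
\end{equation}
Let $\mathcal N(\xi,\theta')$ count the integer matrices $\gamma$ of determinant $u^2$ for which $\mathbf g=\mathbf h^{-1}\mathbf n(\xi)\gamma\mathbf n(\theta')\mathbf h$ has entries at most a suitable $P^{O(1)}$. For $i\leq2$ and $i'\leq1$ we have $R^{-i}\partial_\xi^i\partial_\rho^{i'}f_{\sigma,\rho}\ll P^{O(1)}\mathcal N$. By Sobolev's inequality in $\rho$ and Parseval's identity, it is enough to show that $\int_0^1\int_0^1\mathcal N^2\ll X^\epsilon P^{O(1)}$.

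Write $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$. At most $P^{O(1)}$ of the matrices counted have $c=0$. For each $0<|c|\leq P^{O(1)}R$ there are $P^{O(1)}$ choices of $a$, and then at most $u^2$ classes for $d$ modulo $c$. As $|d+c\theta'|\leq P^{O(1)}$, each class contributes $P^{O(1)}/|c|$ to the integral over $\theta'$. So $\int_0^1\mathcal N\,d\theta'\ll X^\epsilon P^{O(1)}$ for every $\xi$.

For a pointwise bound, let $\mu(\xi)$ be the shortest length in the unimodular lattice $\Z^2\mathbf n(-\xi)\mathbf h$. Choose a basis $v_1,v_2$ with lengths $\mu$ and $O(1/\mu)$. The matrix $\mathbf g$ maps this lattice into $\Z^2\mathbf n(\theta')\mathbf h$, and its adjugate maps the second lattice into the first. So if $\mathcal N\neq0$, the second lattice is $\mu P^{-O(1)}$-separated. There are thus $P^{O(1)}$ choices for $v_1\mathbf g$. The determinant then confines $v_2\mathbf g$ to a line, leaving $P^{O(1)}\mu^{-2}$ choices. Hence $\mathcal N\ll P^{O(1)}\mu(\xi)^{-2}$. Since
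$$\int_0^1\mu(\xi)^{-2}d\xi\leq\sum_{1\leq c\ll\sqrt R}\int_\R\frac{dt}{c^2/R+Rt^2}\ll\log X,$$
the two bounds together prove (\ref{Xi}).

\emph{The final count.} Let $r\sim R$ and $\rho=r/R$. If $\gamma_0=\left(\begin{smallmatrix}x&*\\r&y\end{smallmatrix}\right)\in SL_2(\Z)$, then
$$\mathbf n(x/r)\mathbf h=\gamma_0\mathbf n(-y/r)\mathbf h\mathbf k(\rho).$$
The coset $\sigma(r,y)$ of $\gamma_0$ depends only on $r$ and $y$ modulo $Q$. Therefore
$$F_r(a)=\frac1{\sqrt r}\sum_{\substack{y\in\Z\\(y,r)=1}}f_{\sigma(r,y),\rho}\Big(\frac yr\Big)e\Big(\frac{\bar ay}r\Big).$$
Split $y$ into classes modulo $Q$, detected by additive characters. Remove the coprimality condition by M\"obius inversion, and apply Poisson summation. This gives
$$|F_r(a)|\leq Q\sqrt r\sum_{r=r_1r_2}\frac1{r_1}\sum_{ma\equiv-Q\Mod{r_2}}\Xi(m).$$
The sum of $(1+|m|/R)^{-2}$ over a class modulo $r_2$ is $O(r_1)$. So by Cauchy's inequality,
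$$|F_r(a)|^2\ll X^\epsilon P^{O(1)}R\sum_{r=r_1r_2}\frac1{r_1}\sum_{ma\equiv-Q\Mod{r_2}}(1+|m|/R)^2\,\Xi(m)^2.$$

Fix $m$ and sum over $r_1$, $r_2$ and $a$. As $a\in\mathcal A_r$, we have $qa\equiv t\Mod{r}$ for some $|t|\leq2RP/H$. Then $r_2$ divides $mt+qQ$, which is non-zero because $a$ is regular. So each $t$ allows $O(X^\epsilon(1+|m|/R))$ values of $r_2$. Given $r_2$, the sum of $1/r_1$ is $O(1)$. Given $r$ and $t$, there are at most $(r,q)\leq P$ values of $a$. The total weight attached to $m$ is therefore
$$\ll X^\epsilon P^2(1+|m|/R)R/H.$$
Together with (\ref{Xi}) this proves (\ref{HS}), and hence the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{moment}}
By Lemma \ref{additive} and the definition of $Z$, it suffices to show that
\begin{equation}\label{target}
\int_{\mathcal B}|G(\alpha)|^2d\alpha\ll X^{1+\epsilon}/Z.
\end{equation}
To each $\alpha\in\mathcal B$, apart from a small set treated directly, we shall attach one fraction with denominator at most $X$, and use it to write $G=G_0+G_1$.

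The contribution of $G_0$ is acceptable however this is done. By Lemma \ref{poisson}(i), it is
$$\ll X^\epsilon N^2+X^{1+\epsilon}\sum_{r\leq X}r^{-2}\,\#\{a\Mod{r}:(a,r)=1,\ \operatorname{dist}(a/r,\mathcal B)\leq X^{\epsilon-1}\}.$$
If $r\nmid q$, each such $a$ has $0<\|qa/r\|\leq2/H$, so there are $O(r/H)$ of them. If $r|q$, the definition of $\mathcal B$ forces $r=q$ and $T\ll X^{2\epsilon}$, and then $q\geq H$. The total is $O(X^{1+\epsilon}/H)$.

By Dirichlet's theorem, each $\alpha\in\mathcal B$ can be written as
$$\alpha=\frac ar+\beta,\qquad(a,r)=1,\qquad r\leq Z\sqrt X,\qquad|\beta|\leq\frac1{rZ\sqrt X}.$$
If $r\leq\sqrt X/Z$, we attach $a/r$. In each dyadic range we have $RB\ll\sqrt X/Z$. So by Lemma \ref{poisson}(ii) and (iii), $G_1$ contributes $O(X^{1+\epsilon}/Z^2)$.

From now on $\sqrt X/Z<r\leq Z\sqrt X$, so that $|\beta|\leq1/X$. We distinguish three cases, according to the behaviour of $a$ modulo $r/f$ for the divisors $f\leq Z^3$ of $r$.

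\subsubsection{Some reduction is irregular}
The number of such fractions is
$$\ll X^{1/20+\epsilon}Z^3\sum_{r\leq Z\sqrt X}(r,q)\ll X^{11/20+\epsilon}Z^4.$$
We have $|\beta|\leq r^{-2}$ and $N\leq r\leq N^2$. Summing over $n_1$ first,
$$G(\alpha)\ll1+X^\epsilon N\,\#\{n\leq4N^2:\|n\alpha\|\leq X^\epsilon/N\}\ll X^\epsilon N^2.$$
These $\alpha$ contribute $O(X^{53/60+\epsilon}Z^4)$ to (\ref{target}), which is acceptable.

\subsubsection{Every reduction is regular and isolated}
We attach $a/r$ and use Lemma \ref{poisson} with $B=1$. By (iii), the terms with $f>Z^3$ contribute $O(X^{1+\epsilon}/Z)$. Since $\|qa/r\|\leq2/H$, we have $a\in\mathcal A'_{r/f}$ for $f\leq Z^3$. Apply Proposition \ref{isolated} with $R/f$ in place of $R$, and with $M=Z^3R/f$. Allowing for the $f$ lifts of each residue,
$$\mathcal E_f\ll X^\epsilon\frac{Xf^2}{R^3}\Big(\frac Rf\Big)^3\frac{Z^6}K\ll\frac{X^{1+\epsilon}}{fZ}.$$
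The sum over $f$ is acceptable.

\subsubsection{Some reduction is not isolated}
Here $asc=1+a_0r/f$ for some integer $a_0$, with $s\in\mathcal P$ and $Kr/f\leq sc\leq8Kr/f$. Then
$$\frac ar-\frac{a_0}{fsc}=\frac1{scr}\leq\frac{Z^5}{KX}\leq\frac1X.$$
Let $a'/r'$ be $a_0/(fsc)$ in lowest terms, and attach this fraction to $\alpha$. As $(a_0,s)=1$, we have $s|r'$. Moreover
$$|\alpha-a'/r'|\leq2/X,\qquad\|qa'/r'\|\leq3/H,\qquad\sqrt X/Z\leq r'\leq K^2\sqrt X.$$
The lower bound for $r'$ holds because $a'/r'\neq a/r$.

Use Lemma \ref{poisson} with $B=1$ and $r'\sim R$, writing $f'$ for the divisors of $r'$. By (iii), the terms with $f'>K^5$ contribute $O(X^{1+\epsilon}/K)$. If $f'\leq K^5$, then $f'<D$, so $s$ divides $r'/f'$. Also $a'\in\mathcal A_{r'/f'}$. Proposition \ref{factorable} with $M=K^5R/f'$ gives
$$\mathcal E_{f'}\ll\frac{X^{1+\epsilon}K^{10}}{f'D}\ll\frac{X^{1+\epsilon}}{f'Z}.$$
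This proves (\ref{target}), and Theorem \ref{moment} follows with $\delta_2=1/(400A^3)$.

\section{Proof of Theorem \ref{density}}\label{density proof}
Fix $1/2<\sigma\leq4/5$, and put
$$\theta=\sigma-\frac12,\qquad a=\frac1{2-\sigma},\qquad I=3a(1-\sigma),\qquad\xi=\frac{\delta_2\theta^2}{20}.$$
Then $2/3<a\leq5/6$ and $\xi\leq\theta/10$, and
\begin{equation}\label{identities}
1+a(1-2\sigma)=\frac{3a}2(2-2\sigma)=I,\qquad\frac{3a}2=1+a\theta.
\end{equation}
Replace each character by the primitive character inducing it, and divide the ordinates dyadically. Theorem \ref{density}, with $\delta_1=\delta_2/40$, then follows from the next proposition.

\begin{proposition}\label{dyadic}
Let $q,T\geq1$. The number of pairs $(\chi,\beta+i\gamma)$, counted with multiplicity, with $\chi$ primitive modulo $q$, $L(\beta+i\gamma,\chi)=0$, $\beta\geq\sigma$ and $T\leq1+|\gamma|\leq2T$, is $\ll_{\sigma,\epsilon}(qT)^{I-\theta\xi+\epsilon}$.
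\end{proposition}
\begin{proof}
Write $Q=qT$, which we may suppose large. We detect zeros as in Chapter 12 of \cite{Topics}. Let $Y=Q^{1/2}$ and
$$M(s,\chi)=\sum_{d\leq Q^\epsilon}\mu(d)\chi(d)d^{-s},\qquad b(n)=\sum_{\substack{d|n\\d\leq Q^\epsilon}}\mu(d).$$
At each zero $\rho=\beta+i\gamma$ under consideration,
$$e^{-1/Y}+\sum_{n>Q^\epsilon}\frac{b(n)\chi(n)}{n^\rho}e^{-n/Y}=\frac1{2\pi i}\int_{(1/2-\beta)}L(\rho+s,\chi)M(\rho+s,\chi)Y^s\Gamma(s)ds+o(1).$$
The error term accounts for the pole when $q=1$. So either the integral or the sum over $n$ is $\gg1$.

In the first case, $\int_{|u|\leq\log^2Q}|L(1/2+i\gamma+iu,\chi)|^4du\gg Y^{4\theta}Q^{-O(\epsilon)}$. Theorem 10.1 of \cite{Topics} gives, for $T'\geq2$,
$$\sideset{}{^*}\sum_{\chi\Mod{q}}\int_{-T'}^{T'}|L(1/2+it,\chi)|^4dt\ll(qT')^{1+\epsilon}.$$
There are $O(\log Q)$ zeros in each unit window, so this case accounts for $O(Q^{2-2\sigma+O(\epsilon)})$ zeros. That is acceptable, since $I-(2-2\sigma)=2a\theta(1-\sigma)\geq\theta\xi$.

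In the second case, insert a smooth partition of unity $w(n/N)$, with $w$ fixed and supported on $[1,2]$. Remove the factor $n^{-\beta}e^{-n/Y}$ by Mellin inversion. We find $N=Q^\nu$ with $\epsilon/2\leq\nu\leq1/2+o(1)$, and $t$ with $|t-\gamma|\leq Q^\epsilon$, such that
\begin{equation}\label{large}
\Big|\sum_nb(n)w(n/N)\chi(n)n^{-it}\Big|\gg\frac{N^\sigma}{\log Q}.
\end{equation}
At the cost of a factor $Q^{O(\epsilon)}$, it suffices to bound a set $\mathcal W$ of pairs $(\chi,t)$ satisfying (\ref{large}) with a common $N$, in which the $t$ belonging to each $\chi$ are $1$-spaced. All these pairs have $q(1+|t|)=Q^{1+O(\epsilon)}$.

The mean value theorem (Chapter 7 of \cite{Topics}), applied to the $j$-th power of (\ref{large}) for any bounded $j$, gives
$$|\mathcal W|\ll Q^{O(\epsilon)}\big(Q^{j\nu(2-2\sigma)}+Q^{1+j\nu(1-2\sigma)}\big).$$
By (\ref{identities}), this is $\ll Q^{I-\theta\xi+O(\epsilon)}$ whenever
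$$a+\xi\leq j\nu\leq\frac{3a}2-\xi.$$
If $\nu\geq(a+\xi)/2$, take $j=2$. If $(a+\xi)/3\leq\nu\leq a/2-\xi/3$, take $j=3$. If $\nu<(a+\xi)/3$, then $\nu$ is less than the length of the interval, and some $j\ll1/\epsilon$ works. We are left with
$$|\nu-a/2|\leq\xi/2.$$

In this range we expand $b(n)$. There is a $d\leq Q^\epsilon$ such that at least $Q^{-\epsilon}|\mathcal W|$ of the pairs satisfy
$$|\mathcal D(\chi,t)|\gg N^\sigma Q^{-2\epsilon},\qquad\mathcal D(\chi,t)=\sum_nw\Big(\frac n{N_1}\Big)\chi(n)\Big(\frac n{N_1}\Big)^{-it},$$
where $N_1=N/d$. By Sobolev's inequality,
$$|\mathcal D(\chi,t)|^6\ll\int_{t-1/2}^{t+1/2}\big(|\mathcal D(\chi,u)|^6+|\partial_u\mathcal D(\chi,u)|^6\big)du.$$
The derivative is a sum of the same shape, with weight $-iw(x)\log x$.

Put $X=N_1^3=Q^{3\nu+O(\epsilon)}$. By (\ref{identities}), $1+\theta/2\leq3\nu\leq4/3$. So for small $\epsilon$, Theorem \ref{moment} applies with $\eta=\theta/3$ to each dyadic range of $1+|u|$ that occurs. It gives
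$$|\mathcal W|\ll Q^{O(\epsilon)}X^{2-2\sigma-\delta_2\theta^2/9}\ll Q^{I+3\xi/2-\delta_2\theta^2/9+O(\epsilon)}.$$
Finally, $\delta_2\theta^2/9-3\xi/2=13\xi/18\geq\theta\xi$. This proves Proposition \ref{dyadic}, and with it Theorem \ref{density}.
\end{proof}

\end{document}
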